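\documentclass[10pt]{amsart}
\allowdisplaybreaks
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FC}{\mathscr{F}C}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\rank}{rank}

\title[Functional inequalities on path space imply rectifiability]{Functional inequalities on path space of metric measure spaces imply rectifiability}
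\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H07, 58J65, 53C23, 53C17, 30L99}
\keywords{Path space, integration by parts, functional inequalities, rectifiability, coupling, sub-Riemannian geometry}

\begin{document}

\begin{abstract}
We prove a converse to the basic theorems of stochastic analysis on Riemannian path space. Consider Brownian motion on a doubling metric measure space with a Poincar\'e inequality. We show that the space is rectifiable, with an asymptotically Euclidean heat kernel at almost every point, as soon as its Wiener measure satisfies one of the following: an integration by parts formula for sufficiently many vector fields, a gradient estimate of Naber type, a coupling estimate in $L^p$ for some $p>1$, or a Poincar\'e, log-Sobolev or Talagrand inequality. The constants are arbitrary, and neither the vector fields nor the couplings have to be adapted. This extends the rectifiability theorem of Mondino and Naber to a class of spaces defined without curvature. It also shows that a sub-Riemannian manifold satisfies these inequalities for its horizontal gradient only if it is Riemannian.
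\end{abstract}

\maketitle

\section{Introduction}
Analysis on the path space of a Riemannian manifold rests on the integration by parts formula of B.~K.~Driver \cite{Dri92}. It leads to Poincar\'e and log-Sobolev inequalities for the Wiener measure \cite{Fang,Hsu}, and it is closely related to transportation inequalities and couplings, see \cite{Wang}. A.~Naber \cite{Naber} showed that the sharp forms of such inequalities characterize bounded Ricci curvature, and he used them to define curvature bounds on metric measure spaces. One would like to know on which spaces this analysis can exist at all.

Sub-Riemannian manifolds are the natural test case. They do not satisfy the usual synthetic Ricci bounds \cite{RS}, but inequalities for their heat semigroups often survive with a worse constant. For instance, $|dP_tf|\le CP_t|df|$ holds on the Heisenberg group \cite{Li}. Following \cite{BFG}, Cheng, Grong and Thalmaier \cite{CGT} carried Driver's formula and Naber's inequalities over to sub-Riemannian manifolds with a metric preserving complement. Their gradient depends on the complement and contains vertical derivatives, so that it is not controlled by the sub-Riemannian distance. Likewise, the Talagrand inequality of \cite{FKLLR} on the path space of a Carnot group uses a Cameron--Martin cost rather than the uniform distance. In an intrinsic form, the problem goes back to a question of Kuwada \cite{Kuw}: can two Brownian motions on the Heisenberg group be coupled so that their distance never exceeds a fixed multiple of its initial value? Bonnefont and Juillet \cite{BJ} excluded this for co-adapted couplings.

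In this article we study the problem on an arbitrary doubling metric measure space $(M,d,m)$ with a Poincar\'e inequality. This class contains Riemannian and sub-Riemannian manifolds, spaces with synthetic Ricci bounds, and many spaces of non-integer dimension. For a function $F=f(X_{t_1},\dots,X_{t_n})$ of the Brownian path started at $x$, and for a fixed $2\le q<\infty$, we measure the gradient by
\begin{equation}\label{eq:norm}
\|dF\|_x=\sum_{i=1}^n\big(\E_x|d_if|^q\big)^{1/q}.
\end{equation}
No connection is involved. On a Riemannian manifold, \eqref{eq:norm} dominates the $L^2$-norms of Naber's parallel gradients, so that inequalities such as
\[
|d\,\E_\cdot[F]|(x)\le C\|dF\|_x \qquad\text{or}\qquad \Var_x(F)\le CT\|dF\|_x^2\quad (t_i\le T)
\]
are weak consequences of the classical ones. All they retain is that $C$ does not depend on $n$.

Our main result, Theorem~\ref{th:main}, states that each of these inequalities forces $M$ to be rectifiable: up to a null set, $M$ is a countable union of bi-Lipschitz images of subsets of Euclidean spaces. The same holds for the log-Sobolev and Talagrand inequalities, for couplings with bounded distortion in $L^p$, $p>1$, and for Driver's formula itself. Rectifiability was known for limits of manifolds with lower Ricci bounds \cite{CC}, for $\mathrm{RCD}(K,N)$ spaces \cite{MN}, and for limits under Kato bounds \cite{CMT}. Those proofs rely on the almost rigidity of estimates that become sharp at small scales. Here no constant is close to its Euclidean value, and the hypotheses imply no lower Ricci bound. For sub-Riemannian manifolds we obtain more. On a contact manifold, no non-zero horizontal vector field on path space has an integration by parts formula, so the vertical derivatives in \cite{BFG,CGT} cannot be avoided.

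The idea of the proof is as follows. By duality, each hypothesis provides vector fields $(u_t)$ along the path which have a divergence. They may anticipate, and we know nothing about their regularity. However, the fluctuations of the path near time $t$ at different scales are almost independent, so the single random vector $u_t$ can be correlated with them only in a square summable way. It follows that $\E[u_t|X_t]$, averaged in $t$, is a Killing field up to errors that are square summable over the scales. A Littlewood--Paley argument then turns this property into a first order equation for the heat kernel at small scales, whose solution is the Gaussian. The use of Killing fields on tangent cones is inspired by Rizzi and Stefani \cite{RS}, who obtain them from the Bakry--\'Emery inequality. That an exactly Euclidean heat kernel determines the space was shown by Carron and Tewodrose \cite{CT}.

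The paper is organized as follows. Section~\ref{sec:setting} recalls what we need about metric measure spaces and their heat kernels. In Section~\ref{sec:fields} we introduce admissible vector fields on path space and show in Theorem~\ref{th:Killing} that their means are almost Killing. Section~\ref{sec:main} contains the main result and its proof. In Section~\ref{sec:geometry} we treat sub-Riemannian manifolds and discuss the scope of the hypotheses. Two approximation lemmas are proved in Appendix~\ref{sec:app}.

\section{Brownian motion on metric measure spaces}\label{sec:setting}

\subsection{PI spaces and their differentials}
Let $(M,d)$ be a complete geodesic space with more than one point, and let $m$ be a Borel measure which is finite and positive on balls. Write
\[
\lip f(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)},
\]
and let $\Lip_c$ denote the Lipschitz functions with bounded support. We assume throughout that $M$ is a \emph{PI space} in the following sense. There is $p_0\in[1,2)$, and for each $R>0$ a constant $C_R$, such that
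\begin{equation}\label{eq:PI}
m(2B)\le C_R\,m(B),\qquad \fint_B|f-f_B|\,dm\le C_R\,r\Big(\fint_{2B}(\lip f)^{p_0}dm\Big)^{1/p_0}
\end{equation}
for all balls $B$ of radius $r\le R$ and all Lipschitz $f$. Here $f_B=\fint_Bf\,dm$ is the mean value. Asking for $p_0<2$ rather than $p_0=2$ is harmless, because Poincar\'e inequalities improve themselves \cite{KZ}.

By Cheeger's theorem \cite{Che}, almost all of $M$ is covered by countably many \emph{charts} $(U,\varphi)$. Here $U$ is a Borel set, the components of $\varphi\colon M\to\R^k$ are in $\Lip_c$, and $k$ is bounded independently of the chart. For each Lipschitz $f$ and almost every $x\in U$ there is a unique $c\in\R^k$ with $\lip(f-c\cdot\varphi)(x)=0$. Setting $df=c\cdot d\varphi$ defines a measurable bundle $T^*M$, with dual $TM$. It carries measurable inner products such that
\[
\Lambda^{-1}\lip f\le|df|\le\Lambda\lip f\quad\text{a.e.}
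\]
for a constant $\Lambda$. We fix any one of them. We write $\nabla f$ for the vector field dual to $df$, and $Vf=\langle df,V\rangle$ for a vector field $V$. By means of a measurable orthonormal frame, all fibers are regarded as subspaces of one Euclidean space. De Philippis, Marchese and Rindler \cite{DMR} proved that $\varphi_*(m|_U)$ is absolutely continuous with respect to Lebesgue measure.

\begin{definition}
We call $M$ \emph{rectifiable} if almost all of $M$ is covered by countably many Borel sets $E$, each having a bi-Lipschitz map $\varphi$ onto a subset of some $\R^k$ such that $\varphi_*(m|_E)$ is absolutely continuous.
\end{definition}

\subsection{The heat kernel}
The closure of $\frac12\int|df|^2dm$ on $\Lip_c$ is a strongly local regular Dirichlet form. We denote its domain by $W^{1,2}$, its generator by $\frac12L$ and its semigroup by $P_t$, and we put $(f,g)=\int fg\,dm$. By \cite{Stu}, the parabolic Harnack inequality holds. In particular, the heat kernel $h_t(x,y)$ satisfies, for $t$ in any bounded range,
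\begin{gather}
\frac{C^{-1}\e^{-Cd(x,y)^2/t}}{m(B(x,\sqrt t))}\le h_t(x,y)\le\frac{C\e^{-d(x,y)^2/Ct}}{m(B(x,\sqrt t))},\label{eq:Gauss}\\
|h_t(x,z)-h_t(y,z)|\le C\Big(\frac{d(x,y)}{\sqrt t}\Big)^{\gamma}\frac{\e^{-d(x,z)^2/Ct}}{m(B(x,\sqrt t))}\quad\text{if }d(x,y)\le\sqrt t,\label{eq:Holder}
\end{gather}
for some $\gamma\in(0,1]$, together with the corresponding H\"older estimate in time. The associated diffusion $X$ has infinite lifetime and is called Brownian motion. Its law when started at $x$ is $\PP_x$. The $\sigma$-finite measure $\PP_m=\int\PP_x\,dm(x)$ is stationary and reversible.

\subsection{Notation for small scales}
We use the time scales and length scales
\[
s_j=2^{-j},\qquad r_j=\sqrt{s_j},\qquad j\ge0 .
\]
Since $M$ is geodesic, \eqref{eq:PI} gives $\kappa>1$ such that $m(B(x,\rho r))\le C\e^{(\kappa-1)\rho}m(B(x,r))$ for all $\rho>0$ and $r\le1$. Hence, for $r\le 1$ and $\lambda>0$,
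\begin{equation}\label{eq:moments}
\int\e^{-\kappa d(x,\cdot)/r}dm\le Cm(B(x,r)),\qquad \E_x\big[\e^{\lambda d(x,X_{r^2})/r}\big]\le C_\lambda .
\end{equation}
If $w\in L^1+L^\infty$, then Lebesgue's theorem and a decomposition into annuli show that for almost every $x$,
\begin{equation}\label{eq:Leb}
\lim_{r\to0}\frac1{m(B(x,r))}\int|w-w(x)|\,\e^{-\kappa d(x,\cdot)/r}dm=0 .
\end{equation}
At such a point, $P_tw(x)\to w(x)$ as $t\to0$. For a Lipschitz function $f$ we define
\[
[f]_r(x)=\sup_{z\in M}\ \e^{-\kappa d(x,z)/r}\lip f(z).
\]
Integration along a geodesic gives
\begin{equation}\label{eq:incr}
|f(y)-f(x)|\le r\,[f]_r(x)\,\e^{(\kappa+1)d(x,y)/r}.
\end{equation}

\section{Vector fields and integration by parts on path space}\label{sec:fields}
From now on we fix conjugate exponents $1<p\le2\le q<\infty$.

\subsection{Admissible vector fields}
Let $I$ be an interval $(0,T]$ or $[a,T]$ with $a>0$, and put $\sF_I=\sigma(X_t:t\in I)$. The space $\FC(I)$ of \emph{cylindrical functions} is the linear span of the products $f_1(X_{t_1})\cdots f_n(X_{t_n})$ with $n\ge1$, $f_i\in\Lip_c$ and $t_i\in I$. The Leibniz rule defines partial differentials $d_tF\in T^*_{X_t}M$, which vanish for all but finitely many $t$. As in \eqref{eq:norm}, we set $\|dF\|_x=\sum_t\|d_tF\|_{L^q(\PP_x)}$.

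\begin{definition}
Let $\PP$ be $\PP_x$ or $\PP_m$. A family $u=(u_t)_{t\in I}$ of $\sF_I$-measurable random vectors $u_t\in T_{X_t}M$ is \emph{admissible} for $\PP$ on $I$ if $\sup_t\|u_t\|_{L^p(\PP)}<\infty$ and if there is $Z\in L^p(\PP)+L^\infty(\PP)$ such that
\begin{equation}\label{eq:IBP}
\E[D_uF]=\E[ZF]\quad\text{for all }F\in\FC(I),\qquad\text{where } D_uF=\sum_t\langle d_tF,u_t\rangle .
\end{equation}
If $\PP=\PP_m$, the \emph{mean} of $u$ is the vector field $V_t(y)=\E_m[u_t|X_t=y]$ on $M$.
\end{definition}

On a compact Riemannian manifold, Driver's formula says that the parallel transport of a Cameron--Martin path is admissible. We stress that our definition requires no adaptedness and no regularity, either in $t$ or in the path.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[\rm (a)]
\item Let $\ell$ be a linear functional on $\FC(I)$ with $|\ell(F)|\le A\sum_t\|d_tF\|_{L^q(\PP)}$. Then $\ell(F)=\E[D_uF]$ for a family $u$ with $\|u_t\|_{L^p(\PP)}\le A$.
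\item If $u$ is admissible and $\Phi\in\FC(I)$, then $\Phi u$ is admissible.
\item Let $u$ be admissible for $\PP_x$ on $(0,T]$, and let $0<a<T$. Then there is an admissible field for $\PP_m$ on $[a,T]$ whose mean satisfies $\int\langle\xi,V_t\rangle dm=\E_x\langle\xi(X_t),u_t\rangle$ for all $\xi\in L^q(T^*M)$.
\item Let $u$ be admissible for $\PP_m$. Then $t\mapsto V_t$ is weakly continuous in $L^p(TM)$, and $u$ has a version which is jointly measurable in time and path.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the Hahn--Banach theorem in the $\ell^1$-sum over $t$ of the spaces of $L^q$-sections of $T^*_{X_t}M$. For (b), the Leibniz rule gives \eqref{eq:IBP} for $\Phi u$, with $\Phi Z-D_u\Phi$ in place of $Z$.

For (c), note that $\PP_x$ has the bounded density $h_a(x,X_a)$ with respect to $\PP_m$ on $\sF_{[a,T]}$. Take $h_a(x,X_a)\E_x[u_t|\sF_{[a,T]}]$, and transform $Z$ in the same way.

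For (d), let $\Phi\in\FC(I)$ and $f,\psi\in\Lip_c$. By (b),
\[
\E_m[\Phi\langle d\psi(X_t),u_t\rangle]=\E_m[(\Phi Z-D_u\Phi)\psi(X_t)],
\]
which is continuous in $t$. Moreover, $t\mapsto f(X_t)$ is continuous in $L^q(\PP_m)$. Therefore $t\mapsto\E_m[\Phi\langle\xi(X_t),u_t\rangle]$ is continuous for $\xi=f\,d\psi$, and this is also true for $\Phi=1$. Such forms span a dense subspace of $L^q(T^*M)$, so continuity holds for all $\xi\in L^q(T^*M)$. The case $\Phi=1$ is the first claim. The second follows from Pettis' measurability theorem if we let $\xi$ run through the frame, restricted to sets of finite measure.
\end{proof}

\subsection{Almost Killing fields}
For a vector field $V$ on $M$, define
\[
\sK_s(V;f,\psi)=\int\big\{(P_sf-f)\,V\psi+(P_s\psi-\psi)\,Vf\big\}\,dm .
\]
If $V$ is divergence free, then formally $\sK_s(V;f,\psi)=(f,[P_s,V]\psi)$. On a Riemannian manifold this vanishes for Killing fields.

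\begin{definition}
A vector field $V\in L^p(TM)$ is \emph{almost Killing} if there are non-negative functions $\zeta\in L^p+L^\infty$ and $\alpha_j$, $j\ge j_0$, with $(\sum_j\alpha_j^2)^{1/2}\in L^p$, such that for all $f,\psi\in\Lip_c$ and $j\ge j_0$,
\begin{align}
\Big|\int V\psi\,dm\Big|&\le\int\zeta|\psi|\,dm,\label{eq:div}\\
|\sK_{s_j}(V;f,\psi)|&\le r_j\int\big(\alpha_j[f]_{r_j}+\zeta|f|\big)[\psi]_{r_j}\,dm.\label{eq:Killing}
\end{align}
\end{definition}

Almost Killing fields form a vector space. Since $[\psi]_{r_j}$ and $P_{s_j}\psi$ are bounded and integrable, a cut-off argument extends \eqref{eq:Killing} to all bounded Lipschitz functions $f$.

\begin{theorem}\label{th:Killing}
Let $u$ be admissible for $\PP_m$ on $[a,T]$, with mean $V_t$, and let $\chi\in C_c^\infty(a,T)$. Then $V=\int\chi(t)V_t\,dt$ is almost Killing.
\end{theorem}

\subsection{Proof of Theorem~\ref{th:Killing}}
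We first show that a single random vector cannot be correlated with many scales.

\begin{lemma}\label{lem:lacunary}
Let $Y\in L^p(\PP_x)$ be vector valued, and put
\[
a_j=\E_x\Big[\big|\E_x[Y|X_{s_j}]-\E_x[Y]\big|\,\e^{(\kappa+1)d(x,X_{s_j})/r_j}\Big].
\]
Then $(\sum_{j\ge0}a_j^2)^{1/2}\le C\|Y\|_{L^p(\PP_x)}$, where $C$ does not depend on $x$.
\end{lemma}

\begin{proof}
We can write $a_j=\E_x\langle Y,\eta_j\rangle$, where $\eta_j=g_j(X_{s_j})-\E_x[g_j(X_{s_j})]$ and $|g_j|\le\e^{(\kappa+1)d(x,\cdot)/r_j}$. Let $i>j$ and $G=P_{s_j-s_i}g_j$. Since $s_j/2\le s_j-s_i\le s_j$, the estimates \eqref{eq:Holder} and \eqref{eq:moments} give
\[
|G(y)-G(x)|\le C\big(d(x,y)/r_j\big)^\gamma\e^{(\kappa+1)d(x,y)/r_j},\qquad y\in M.
\]
Write $\sF_s=\sF_{(0,s]}$. As $\E_x[\eta_j|\sF_{s_i}]=G(X_{s_i})-\E_x[G(X_{s_i})]$, we obtain
\[
\big\|\E_x[\eta_j|\sF_{s_{j+l}}]\big\|_q\le Cr_l^\gamma,\qquad l\ge1,
\]
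and this holds for $l=0$ as well, by \eqref{eq:moments}. Thus $\eta_j=\sum_{l\ge0}\eta_{j,l}$ in $L^q$, where
\[
\eta_{j,l}=\E_x[\eta_j|\sF_{s_{j+l}}]-\E_x[\eta_j|\sF_{s_{j+l+1}}],\qquad\|\eta_{j,l}\|_q\le Cr_l^\gamma .
\]
For fixed $l$ and decreasing $j$, these are martingale differences. Since $q\ge2$, the inequalities of Burkholder and Minkowski give $\|\sum_jc_j\eta_{j,l}\|_q\le Cr_l^\gamma(\sum_jc_j^2)^{1/2}$ for each finite sequence $(c_j)$. Summing over $l$, we get $\sum_jc_ja_j\le C\|Y\|_p(\sum_jc_j^2)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Killing}]
Choose $j_0$ such that $s_{j_0}\le a$ and $t+s_{j_0}<T$ on the support of $\chi$. For $j\ge j_0$ and $t\in[a,T]$, let
\begin{gather*}
U_t(x)=\E_m\big[|u_t|^p\big|X_t=x\big]^{1/p},\qquad\zeta_t(x)=\E_m\big[|Z|^p\big|X_t=x\big]^{1/p},\\
\alpha^\pm_{j,t}(x)=\E_m\Big[\big|\E_m[u_t|X_t,X_{t\pm s_j}]-V_t(X_t)\big|\,\e^{(\kappa+1)d(X_t,X_{t\pm s_j})/r_j}\,\Big|\,X_t=x\Big].
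\end{gather*}
By Lemma~\ref{lem:basic}\,(d), we may take these to be measurable in $(t,x)$. Given $X_t=x$, both $X_{t+\cdot}$ and $X_{t-\cdot}$ are Brownian motions started at $x$. Lemma~\ref{lem:lacunary} therefore shows that
\begin{equation}\label{eq:alphat}
\Big(\sum_{j\ge j_0}(\alpha^\pm_{j,t})^2\Big)^{1/2}\le CU_t .
\end{equation}

Write $s=s_j$ and $r=r_j$, and apply \eqref{eq:IBP} to $F=f(X_t)(\psi(X_{t+s})-\psi(X_t))$. We have
\begin{align*}
D_uF={}&\langle df(X_t),u_t\rangle\big(\psi(X_{t+s})-\psi(X_t)\big)\\
&+f(X_t)\langle d\psi(X_{t+s}),u_{t+s}\rangle-f(X_t)\langle d\psi(X_t),u_t\rangle .
\end{align*}
In the expectation of each term, we replace $u$ by its mean. By \eqref{eq:incr}, the error in the first term is at most $r\int\alpha^+_{j,t}|df|[\psi]_r\,dm$. The error in the second term equals
\[
\E_m\big[(f(X_t)-f(X_{t+s}))\langle d\psi(X_{t+s}),u_{t+s}-V_{t+s}(X_{t+s})\rangle\big],
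\]
and is thus at most $r\int\alpha^-_{j,t+s}[f]_r|d\psi|\,dm$ in absolute value. There is no error in the third term. Finally, $|\E_m[ZF]|\le Cr\int\zeta_t|f|[\psi]_r\,dm$ by \eqref{eq:moments} and \eqref{eq:incr}. Altogether,
\begin{multline*}
\Big|\int\big\{P_sf\,V_{t+s}\psi-f\,V_t\psi+(P_s\psi-\psi)V_tf\big\}dm\Big|\\
\le Cr\int\big((\alpha^+_{j,t}+\alpha^-_{j,t+s})[f]_r+\zeta_t|f|\big)[\psi]_r\,dm .
\end{multline*}

We now integrate the expression inside the absolute value against $\chi(t)\,dt$. With $\bar U=\int_a^TU_t\,dt\in L^p$, we have
\[
\Big|\int\chi(t)V_{t+s}\,dt-V\Big|=\Big|\int(\chi(t-s)-\chi(t))V_t\,dt\Big|\le Cs\bar U,
\]
and $|P_sf|\le|f|+Cr[f]_r$. This proves \eqref{eq:Killing} with
\[
\alpha_j=C\int_a^T(\alpha^+_{j,t}+\alpha^-_{j,t})\,dt+Cs_j\bar U,\qquad\zeta=C\int_a^T\zeta_t\,dt+C\bar U .
\]
By \eqref{eq:alphat} and Minkowski's inequality, $(\sum_j\alpha_j^2)^{1/2}\le C\bar U$. The estimate \eqref{eq:div} follows from \eqref{eq:IBP} with $F=\psi(X_t)$.
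\end{proof}

\section{Rectifiability and functional inequalities on path space}\label{sec:main}

\subsection{Conditions that imply rectifiability}
We now state the main result. We write $\Var_x$ and $\Ent_x$ for variance and entropy with respect to $\PP_x$, and $W_{2,T}$ for the $L^2$-Wasserstein distance on $C([0,T];M)$ with the uniform metric. The exponent $p>1$ may be arbitrarily close to $1$.

\begin{theorem}[Rectifiability from analysis on path space]\label{th:main}
Let $M$ be a PI space satisfying one of the following conditions.
\begin{enumerate}[\rm (i)]
\item \emph{(Integration by parts)} For some $x\in M$ and $0<t<T$, there are countably many admissible fields $u^l$ for $\PP_x$ on $(0,T]$ such that the vectors $u^l_t$ span $T_{X_t}M$ almost surely.
\item \emph{(Gradient estimate)} There are $C,T>0$ such that for each $F\in\FC((0,T])$,
\[
|d\,\E_\cdot[F]|(x)\le C\|dF\|_x\quad\text{for almost every }x.
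\]
\item \emph{(Coupling)} There are $C,T>0$ such that for all $x,y\in M$, some coupling $(X,Y)$ of $\PP_x$ and $\PP_y$ satisfies
\[
\sup_{t\le T}\E\big[d(X_t,Y_t)^p\big]^{1/p}\le Cd(x,y).
\]
\item \emph{(Poincar\'e inequality)} For almost every $x$ there is $C_x$ such that for all small $T$,
\[
\Var_x(F)\le C_xT\|dF\|_x^2,\qquad F\in\FC((0,T]).
\]
\item \emph{(Log-Sobolev inequality)} For almost every $x$ there is $C_x$ such that for all small $T$,
\[
\Ent_x(F^2)\le C_xT\|dF\|_x^2,\qquad F\in\R+\FC((0,T]).
\]
\item \emph{(Talagrand inequality)} For almost every $x$ there is $C_x$ such that for all small $T$ and all probability densities $\varrho$ on $C([0,T];M)$,
\[
W_{2,T}(\varrho\,\PP_x,\PP_x)^2\le C_xT\Ent_x(\varrho).
\]
\end{enumerate}
Then the following statements hold.

\smallskip\noindent{\rm I.} The space $M$ is rectifiable. More precisely, almost all of each chart $(U,\varphi)$ is covered by countably many Borel sets on which $\varphi$ is bi-Lipschitz.

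\smallskip\noindent{\rm II.} For almost every $x\in U$ and every $A>0$,
\begin{equation}\label{eq:LLT}
\lim_{t\to0}\ \sup_{y\in B(x,A\sqrt t)}\Big|\frac{h_t(x,y)}{h_t(x,x)}-\exp\Big(-\frac{|\varphi(y)-\varphi(x)|_x^2}{2t}\Big)\Big|=0,
\end{equation}
where $|v|_x^2=v\cdot\Gamma(x)^{-1}v$ and $\Gamma=(\langle d\varphi^a,d\varphi^b\rangle)_{a,b}$.
\end{theorem}

The proof passes through the following property.
\begin{itemize}
\item[(S)] There are countably many almost Killing fields which span $T_xM$ for almost every $x$.
\end{itemize}
In Section~\ref{ss:partI} we show that each of (i)--(vi) implies (S). In Sections~\ref{ss:blowup} and~\ref{ss:partII} we show that (S) implies I and II.

\subsection{Proof of Theorem~\ref{th:main}: from path space to vector fields}\label{ss:partI}
We begin with the implications among the conditions. Applying (v) to $1+\ve F$ and letting $\ve\to0$ gives (iv).

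\medskip\noindent\emph{(iii) $\Rightarrow$ (ii) and (vi) $\Rightarrow$ (iv).}
Let $F=f(X_{t_1},\dots,X_{t_n})$. By Cheeger's theorem, if $d(x_i,y_i)\le\delta$ for all $i$, then
\[
|f(y_1,\dots,y_n)-f(x_1,\dots,x_n)|\le\sum_i\big(\Lambda|d_if|+\eta_\delta\big)(x_1,\dots,x_n)\,d(x_i,y_i),
\]
where $\eta_\delta\to0$ boundedly and almost everywhere as $\delta\to0$. Let $X$ have law $\PP_x$, let $Y$ be any process on the same probability space, and put $D=\sup_{t\le T}\|d(X_t,Y_t)\|_p$. Then
\[
|\E F(Y)-\E F(X)|\le\big(\Lambda\|dF\|_x+n\|\eta_\delta\|_{L^q(\PP_x)}\big)D+2n\|f\|_\infty(D/\delta)^p .
\]
Since $p>1$, it follows that
\begin{equation}\label{eq:expand}
|\E F(Y)-\E F(X)|\le\big(\Lambda\|dF\|_x+o(1)\big)D\quad\text{as }D\to0 .
\end{equation}
Under (iii), the function $\E_\cdot[F]$ is Lipschitz, and \eqref{eq:expand} gives $\lip\E_\cdot[F](x)\le C\Lambda\|dF\|_x$. This proves (ii). Under (vi), we linearize as in \cite{OV}. For $\varrho=1+\ve(F-\E_xF)$ we have $\Ent_x(\varrho)\le\ve^2\Var_x(F)$. Applying \eqref{eq:expand} to an optimal coupling gives
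\[
\ve\Var_x(F)\le\big(\Lambda\|dF\|_x+o(1)\big)\,\ve\,(C_xT\Var_x(F))^{1/2},
\]
and (iv) follows.

\medskip
It remains to deduce (S) from (i), (ii) and (iv). Suppose that (S) fails. Choose a countable family of almost Killing fields which is $L^p$-dense among all of them. It fails to span on a set of positive measure. Hence there is a bounded section $\xi\ne0$ of $T^*M$, vanishing outside a set of finite measure, such that $\langle\xi,V\rangle=0$ almost everywhere for every almost Killing field $V$. By Theorem~\ref{th:Killing} and Lemma~\ref{lem:basic}\,(c),\,(d),
\begin{equation}\label{eq:invisible}
\E\langle\xi(X_t),u_t\rangle=0
\end{equation}
whenever $u$ is admissible for $\PP_m$ on $[a,T]$, or for some $\PP_x$ on $(0,T]$, and $t$ is an interior time. We show that each of the three conditions contradicts this.

\medskip\noindent\emph{(i) $\Rightarrow$ (S).}
Applying \eqref{eq:invisible} to $\Phi u^l$ for all $\Phi\in\FC((0,T])$, we see that $\langle\xi(X_t),u^l_t\rangle=0$ almost surely. Thus $\xi(X_t)=0$. Since $h_t>0$, we get $\xi=0$.

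\medskip\noindent\emph{(ii) $\Rightarrow$ (S).}
Consider finite sums $F=\sum_lg_l(X_0)F_l$, with $g_l$ bounded and measurable and $F_l\in\FC((0,T])$. Put
\[
d_tF=\sum_lg_l(X_0)\,d_tF_l,\qquad\ell(F)=\sum_l\int g_l\,\langle\xi,d\,\E_\cdot[F_l]\rangle\,dm .
\]
Outside one null set, (ii) holds for all rational, and hence for all real, linear combinations of the $F_l$. Therefore $|\ell(F)|\le C\|\xi\|_p\sum_t\|d_tF\|_{L^q(\PP_m)}$. As in Lemma~\ref{lem:basic}\,(a), we obtain $\ell(F)=\E_m[D_uF]$ for a family $(u_t)_{0<t\le T}$ which is bounded in $L^p(\PP_m)$. Let $V_t$ be its mean.

If $F\in\FC([a,T])$, then $\E_\cdot[F]=P_aG$ with $G(y)=\E_m[F|X_a=y]$. The functional $G\mapsto\int\langle\xi,dP_aG\rangle dm$ is bounded on $L^2$, so $\ell(F)=\E_m[z(X_a)F]$ for some $z\in L^2\subset L^p+L^\infty$. Hence $\E_m[u_t|\sF_{[a,T]}]$ is admissible on $[a,T]$. As $a$ is arbitrary, \eqref{eq:invisible} gives $\int\langle\xi,V_t\rangle dm=0$ for $0<t<T$. On the other hand, for $f,\psi\in\Lip_c$ and $t\to0$,
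\begin{align*}
\int f\,V_t\psi\,dm&=\E_m[f(X_0)\langle d\psi(X_t),u_t\rangle]+o(1)\\
&=\int f\langle\xi,dP_t\psi\rangle\,dm+o(1)\ \longrightarrow\ \int\langle\xi,f\,d\psi\rangle\,dm .
\end{align*}
By density, $\int\langle\xi,V_t\rangle dm\to\int|\xi|^2dm$. Thus $\xi=0$.

\medskip\noindent\emph{(iv) $\Rightarrow$ (S).}
Choose a point $x$ in a chart such that (iv) holds at $x$, $\xi(x)=c\cdot d\varphi(x)\neq0$, and the function $\psi=c\cdot\varphi$ satisfies
\[
\lip\psi(x)>0,\qquad P_t(|d\psi-\xi|^q)(x)\to0\quad\text{as }t\to0 .
\]
This is possible by \eqref{eq:Leb}, applied to $|c'\cdot d\varphi-\xi|^q$ for all rational $c'$. Let $t$ be small, $T=2t$, $Z=\psi(X_t)-\E_x\psi(X_t)$ and $v(t)=\E_x[Z^2]$. By (iv) and Lemma~\ref{lem:basic}\,(a), there is a field $u$ satisfying \eqref{eq:IBP} for this $Z$, with $\|u_t\|_p^2\le2C_xt\,v(t)$. By \eqref{eq:invisible},
\[
v(t)=\E_x\langle(d\psi-\xi)(X_t),u_t\rangle\le\big(2C_xt\,v(t)\big)^{1/2}\,P_t(|d\psi-\xi|^q)(x)^{1/q}.
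\]
Thus $v(t)=o(t)$. However, there are $\delta>0$ and points $y\to x$ with $|\psi(y)-\psi(x)|\ge\delta d(x,y)$. Put $t=d(x,y)^2$. For a small fixed $\delta'$, the values of $\psi$ on $B(x,\delta'\sqrt t)$ and on $B(y,\delta'\sqrt t)$ differ by at least $\delta\sqrt t/2$. By \eqref{eq:Gauss}, the probability that $X_t$ lies in either one of these balls is bounded from below. So $v(t)/t$ does not tend to zero, which is a contradiction. \qed

\subsection{Almost Killing fields at small scales}\label{ss:blowup}
Assume (S) and fix a chart $(U,\varphi)$. Let $x_0\in U$ be a point at which the fields in (S) span, and at which the following countably many functions are finite and satisfy \eqref{eq:Leb}:
\[
1_U,\qquad\Gamma,\qquad|V-c\cdot\nabla\varphi|^p,\qquad\zeta^p,\qquad\Big(\sum\nolimits_{j\ge J}\alpha_j^2\Big)^{p/2}.
\]
Here $V$ runs through the family in (S), with its functions $\zeta,\alpha_j$, while $c\in\mathbb Q^k$ and $J\ge j_0$. Almost every point of $U$ has these properties. After an affine change of $\varphi$, we may assume that $\varphi(x_0)=0$ and that $\Gamma(x_0)$ is the identity. Taking linear combinations, we find almost Killing fields $V^1,\dots,V^k$ with $V^a(x_0)=\nabla\varphi^a(x_0)$.

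We pass to the rescaled spaces
\[
M_n=\big(M,\ d/r_n,\ m/m(B(x_0,r_n))\big).
\]
They satisfy \eqref{eq:PI}--\eqref{eq:moments} with constants independent of $n$. On $M_n$ we replace $\varphi$ by $\varphi/r_n$ and $V^a$ by $r_nV^a$. Then $|d\varphi|$ and $|V^a|$ are unchanged. For large $n$, the estimates \eqref{eq:div} and \eqref{eq:Killing} hold on $M_n$ for all $j\ge0$, with $\alpha_{n+j}$ and $r_n\zeta$ in place of $\alpha_j$ and $\zeta$.

\emph{From here on all objects live on $M_n$. The index $n$ is omitted, limits are taken as $n\to\infty$, and constants do not depend on $n$.} We write $b\approx b'$ if $b-b'\to0$, and we put $B_R=B(x_0,R)$ and $\varpi=\e^{-\kappa d(x_0,\cdot)}$. Fix $a$ and write
\[
V=V^a,\qquad\phi=\varphi^a,\qquad\partial f=\partial_af=\langle d\phi,df\rangle,\qquad\alpha=\Big(\sum\nolimits_{j\ge0}\alpha_j^2\Big)^{1/2}.
\]
The tails of the convergent series $\sum_j\alpha_j(x_0)^2$ tend to zero. So the choice of $x_0$ gives
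\begin{equation}\label{eq:small}
\int\big(|V-\nabla\phi|^p+\alpha^p+\zeta^p\big)\varpi\,dm\to0 .
\end{equation}

Call a sequence of functions \emph{confined} if it is uniformly bounded and supported in a fixed ball $B_A$. Call it \emph{tame} if it is also uniformly Lipschitz. Let $\cB$ be the closure of the confined sequences for the seminorm $\limsup\|\cdot\|_2$. Let $\cR\subset\cB$ be the closure of the tame sequences for the seminorm $\limsup\|\cdot\|_{W^{1,2}}$. Then
\begin{equation}\label{eq:classes}
\partial\cR\subset\cB,\qquad P_s\cB\subset\cR\quad(s>0).
\end{equation}
The first inclusion is clear, and the second is Lemma~\ref{lem:trunc}. Note that $[\psi]_{r_j}\le C\varpi$ for all $j\ge0$ if $\psi$ is tame.

\begin{lemma}\label{lem:weak}
For $f,\psi\in\cR$ and $s>0$, we have $(f,\partial\psi)\approx-(\partial f,\psi)$ and $(P_sf,\partial\psi)\approx(f,\partial P_s\psi)$.
\end{lemma}

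\begin{proof}
Let $f,\psi$ be tame. By \eqref{eq:small}, the estimate \eqref{eq:div} for $f\psi$ gives the first relation, and \eqref{eq:Killing} gives
\begin{equation}\label{eq:Kzero}
\sK_{s_j}(\nabla\phi;f,\psi)\approx0\quad\text{for each }j\ge0 .
\end{equation}
Both extend to $\cR$ by continuity. Together with \eqref{eq:classes}, they show that
\[
(P_sf,\partial\psi)\approx-(\partial f,P_s\psi)\approx(f,\partial P_s\psi)
\]
for $s=s_j$. The set of times for which the second relation of the lemma holds on all of $\cR$ is closed under addition, by \eqref{eq:classes}. It is also closed in $(0,\infty)$, because $s\mapsto P_s$ is norm continuous from $L^2$ to $W^{1,2}$, uniformly in $n$.
\end{proof}

Lemma~\ref{lem:weak} only gives weak convergence. It does not exclude that $\partial\psi$ oscillates at scales much smaller than that of $\psi$. To rule this out, we use the square summability of the $\alpha_j$. For $\psi\in W^{1,2}$ put
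\[
\beta_j(\psi)=r_j^{-1}|P_{s_j}\psi-\psi|,\qquad S_J(\psi)=\Big(\sum\nolimits_{j>J}\|\beta_j(\psi)\|_2^2\Big)^{1/2}.
\]
The spectral theorem gives
\begin{equation}\label{eq:spectral}
\sum\nolimits_{j\ge0}\|\beta_j(\psi)\|_2^2\le C\|d\psi\|_2^2,\qquad S_J(\psi)\le Cr_J\|L\psi\|_2 .
\end{equation}

\begin{lemma}\label{lem:high}
For $g\in\cB$, $\psi\in\cR$, $J\ge0$ and $0<\ve<1$,
\[
\limsup\big|(g,(1-P_{s_J})\partial\psi)\big|\le\limsup\|g\|_2\big(C\sqrt\ve\,\|d\psi\|_2+C_\ve S_J(\psi)\big).
\]
The constants do not depend on $g$, $\psi$ or $J$, and $C$ does not depend on $\ve$.
\end{lemma}

\begin{proof}
By continuity and \eqref{eq:spectral}, we may assume that $\psi$ is tame and supported in $B_A$, and that $g$ is confined with $|g|\le1$. Let $f_j$ be the Lipschitz approximations of $P_{s_j}g$ from Lemma~\ref{lem:square}. For $N>J$ put
\[
\Theta=\sum_{J<j\le N}(1-P_{s_j})f_j,\qquad\omega_j=r_j[f_j]_{r_j},\qquad\beta_j=\beta_j(\psi),
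\]
and let $\omega$ and $\beta$ be the $\ell^2$-norms of $(\omega_j)_{j\ge0}$ and $(\beta_j)_{j\ge0}$. We have $|(P_{s_j}\psi-\psi)Vf_j|\le\Lambda|V|\omega_j\beta_j$. Apply \eqref{eq:Killing} to $f_j$, sum over $j$, and write $V=\nabla\phi+(V-\nabla\phi)$. This yields
\begin{equation}\label{eq:sum}
|(\Theta,\partial\psi)|\le\Lambda\|d\phi\|_\infty\sum_{j>J}\int\omega_j\beta_j\,dm+C_\psi\,\mathrm{Err},
\end{equation}
where
\[
\mathrm{Err}=\int|V-\nabla\phi|\big(|\Theta|\varpi+\omega\beta\big)dm+\int(\alpha\omega+\zeta)\varpi\,dm .
\]
Outside $B_{A+1}$, we have $\beta_j\le r_j^{-1}P_{s_j}|\psi|\le C_\psi r_j\varpi$ by \eqref{eq:moments}. Hence $\beta\le C_\psi(1+\beta)\varpi$ everywhere. By Lemma~\ref{lem:square}\,(b), the functions $\Theta$, $\omega$ and $\beta$ are bounded in $L^{2q}(\varpi\,dm)$, uniformly in $n$ and $N$. So H\"older's inequality and \eqref{eq:small} show that $\mathrm{Err}\to0$, uniformly in $N$.

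By Lemma~\ref{lem:square}\,(a), the first term on the right of \eqref{eq:sum} is at most $C_\ve\|g\|_2S_J(\psi)$. Replacing $\Theta$ by $(P_{s_N}-P_{s_J})g$ changes the left side by at most $C\sqrt\ve\|g\|_2\|d\psi\|_2$. Now let $N\to\infty$, and then $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}: from vector fields to rectifiability}\label{ss:partII}
We keep the setting of Section~\ref{ss:blowup}. Fix $\tau\in[1,2]$ and let
\[
w=h_\tau(x_0,\cdot),\qquad K=K_a=\tau\,\partial w+\phi\,w .
\]
In Euclidean space $K$ vanishes. We will prove that $\|K\|_2\to0$. By \eqref{eq:Gauss} and the bound $|\phi|\le Cd(x_0,\cdot)$, both $h_s(x_0,\cdot)$ and $\phi w$ belong to $\cB$. By \eqref{eq:classes} and the semigroup property, $h_s(x_0,\cdot)\in\cR$ for every $s>0$, and hence $K\in\cB$.

\medskip\noindent\emph{Step 1: $K$ tends to zero weakly.}
Let $g$ be tame and $0<\delta<1$, and put $f=h_\delta(x_0,\cdot)$ and $s=\tau-\delta$. By the Leibniz rule,
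\[
\frac d{d\sigma}(\phi P_\sigma f,P_{s-\sigma}g)=\frac12(P_\sigma f,\partial P_{s-\sigma}g)-\frac12(\partial P_\sigma f,P_{s-\sigma}g).
\]
The right side is bounded uniformly in $n$ and $\sigma\in(0,s)$. For each $\sigma$, it is $\approx-(\partial P_sf,g)$ by Lemma~\ref{lem:weak}. Since $P_sf=w$, dominated convergence gives
\[
(s\,\partial w+\phi w,g)\approx(\phi f,P_sg).
\]
By \eqref{eq:moments}, $|(\phi f,P_sg)|\le\|g\|_\infty\E_{x_0}|\phi(X_\delta)|\le C\sqrt\delta$. Also $\|\partial w\|_2\le C$. Letting $\delta\to0$, we obtain $(K,g)\approx0$. By continuity, this holds for all $g\in\cR$.

\medskip\noindent\emph{Step 2: $K$ tends to zero strongly.}
Since $P_{s_J}K\in\cR$, Step 1 shows that for every $J$,
\[
\|K\|_2^2\approx\tau\big(K,(1-P_{s_J})\partial w\big)+\big(K,(1-P_{s_J})(\phi w)\big).
\]
We have $\|Lw\|_2\le C$. By Lemma~\ref{lem:high} and \eqref{eq:spectral}, the upper limit of the first term is at most $C\sqrt\ve+C_\ve r_J$. Let $\theta_R$ be a $1$-Lipschitz cut-off function which equals $1$ on $B_R$ and $0$ outside $B_{R+1}$. The second term is at most
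\[
C\|(1-\theta_R)\phi w\|_2+Cr_J\|d(\theta_R\phi w)\|_2\le C\e^{-R}+C_Rr_J .
\]
Letting $J\to\infty$, and then $\ve\to0$ and $R\to\infty$, we conclude that $\|K_a\|_2\to0$ for $a=1,\dots,k$.

\medskip\noindent\emph{Step 3: proof of II.}
Let $\Psi=w\,\e^{|\varphi|^2/2\tau}$. For every $R$, the functions
\[
\partial_a\Psi=\tau^{-1}\e^{|\varphi|^2/2\tau}\Big(K_a+w\sum_b(\Gamma^{ab}-\delta^{ab})\varphi^b\Big)
\]
tend to zero in $L^2(B_R)$. On the set $E=\{x\in U:\Gamma(x)\ge\frac12\}$, the $d\varphi^a$ form a basis and $|d\Psi|^2\le2\sum_a(\partial_a\Psi)^2$. Moreover, $m(B_R\setminus E)\to0$, and $d\Psi$ is bounded in $L^2(B_R)$. As $p_0<2$, it follows that $d\Psi\to0$ in $L^{p_0}(B_R)$ for every $R$.

By \eqref{eq:PI}, the mean oscillation of $\Psi$ on each $B_R$ tends to zero. By \eqref{eq:Holder}, the functions $\Psi$ are uniformly H\"older continuous there. Hence $\sup_{B_R}|\Psi-\Psi(x_0)|\to0$, and $\Psi(x_0)=h_\tau(x_0,x_0)\ge C^{-1}$. In terms of the original space, this is \eqref{eq:LLT} along the times $t=\tau s_n$. The convergence is uniform in $\tau\in[1,2]$, by the H\"older continuity of the heat kernel in time. This proves II.

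\medskip\noindent\emph{Step 4: proof of I.}
We return to the original space. By \eqref{eq:Gauss}, there is $A$ such that $h_t(x,y)\le\frac14h_t(x,x)$ whenever $t\le1$ and $d(x,y)=A\sqrt t$. Suppose that \eqref{eq:LLT} holds at $x$, and take $t=d(x,y)^2/A^2$. For all $y\ne x$ close to $x$, we get
\[
\exp\Big(-\frac{A^2|\varphi(y)-\varphi(x)|_x^2}{2d(x,y)^2}\Big)\le\frac12 .
\]
So almost all of $U$ is covered by the relatively closed sets
\[
U_l=\{x\in U:\ |\varphi(y)-\varphi(x)|\ge d(x,y)/l\ \text{ for all }y\in B(x,1/l)\},\qquad l\ge1 .
\]
Divide $U_l$ into countably many Borel sets of diameter less than $1/l$. On each of them $\varphi$ is bi-Lipschitz, and the image of $m$ is absolutely continuous by \cite{DMR}. \qed

\section{On the geometry of the path space inequalities}\label{sec:geometry}

\subsection{Sub-Riemannian manifolds}
Let $(M,H,g)$ be a compact connected sub-Riemannian manifold, with $H$ bracket-generating and $m$ a smooth positive measure, or let it be a Carnot group with its Haar measure. With its sub-Riemannian distance, $M$ is a PI space \cite{NSW,Jer}. For Lipschitz $f$, the function $\lip f$ equals the length of the horizontal gradient almost everywhere \cite{Che,HK}. So the measurable tangent bundle of Section~\ref{sec:setting} is $H$, and we give it the metric $g$. Then $L$ is the sub-Laplacian, the quantity $\|dF\|_x$ contains only horizontal derivatives, and admissible fields are horizontal. In this subsection, $TM$ denotes the ordinary tangent bundle.

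\begin{corollary}\label{cor:SR}
If $H\ne TM$, then each of the conditions {\rm (i)--(vi)} fails, for every $p>1$. If $M$ is compact and $H=TM$, then all of them hold.
\end{corollary}

\begin{proof}
The charts have dimension $k=\rank H$, and the sub-Riemannian distance dominates a Riemannian one. If $k<\dim M$, a bi-Lipschitz image of a subset of $\R^k$ is therefore a null set, so that statement I of Theorem~\ref{th:main} fails. In the Riemannian case, (i), (iii), (v) and (vi) are classical \cite{Dri92,Hsu,Wang}, and they imply (ii) and (iv).
\end{proof}

In particular, the answer to Kuwada's question is negative also for couplings that are not co-adapted. We can locate the admissible directions more precisely. The bracket of two horizontal vector fields is tensorial modulo $H$, so we may define the space of \emph{Cauchy characteristics}
\[
\Ch_y=\{v\in H_y:\ [v,v']=0\bmod H_y\ \text{ for all }v'\in H_y\}.
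\]
On a contact manifold, $\Ch=0$.

\begin{theorem}\label{th:Cauchy}
Let $u$ be admissible for $\PP_x$ on $(0,T]$. Then $u_t\in\Ch_{X_t}$ almost surely, for each $0<t<T$. If $\Ch=0$, then $u_t=0$, and there are no $x$, $T$ and $C$ such that $\Var_x(F)\le C\|dF\|_x^2$ for all $F\in\FC((0,T])$.
\end{theorem}

\begin{proof}
Let $V$ be almost Killing, and let $Y_1,\dots,Y_k$ be a local orthonormal frame of $H$. Given $x_0$, let $Y$ be the combination of the $Y_a$ with constant coefficients such that $Y(x_0)=V(x_0)$. For almost every $x_0$, the argument leading to \eqref{eq:Kzero} gives $\sK_{s_j}(Y;f,\psi)\approx0$ on the rescaled spaces, for all tame $f,\psi$. This argument does not use (S).

Take privileged coordinates at $x_0$ and dilate them, see \cite{Bel}. The rescaled fields $Y_a$ and $Y$ converge, locally with all derivatives, to their nilpotent approximations $\hat Y_a$ and $\hat Y$, which are divergence free. The measures converge in the same sense to a multiple of Lebesgue measure, and $L$ converges to $\hat L=\sum_a\hat Y_a^2$. Fixed test functions $f,\psi$ of the dilated coordinates define tame sequences. They satisfy $\|P_sf-f-\frac s2Lf\|_\infty\le Cs^2$ uniformly in $n$, and similarly for $\psi$. Let $n\to\infty$, divide by $s_j$ and let $j\to\infty$. We find that
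\[
\int\big(\hat Lf\,\hat Y\psi+\hat L\psi\,\hat Yf\big)=0,
\]
that is, $[\hat L,\hat Y]=0$. The principal symbol of this commutator at the origin gives
\[
\sum_a\eta\big(\hat Y_a(0)\big)\,\eta\big([\hat Y,\hat Y_a](0)\big)=0\quad\text{for every covector }\eta .
\]
The vectors $\hat Y_a(0)$ form a basis of the coordinate subspace of weight one. The vector $[\hat Y,\hat Y_a](0)$ lies in the subspace of weight two, and it represents $[Y,Y_a](x_0)$ modulo $H$. So all these brackets vanish, and $V(x_0)\in\Ch_{x_0}$.

Consequently, \eqref{eq:invisible} holds for every bounded $\xi$ which annihilates $\Ch$ and has bounded support. Applying it to $\Phi u$ for all cylindrical $\Phi$ proves the first claim. Finally, let $\Ch=0$, and suppose that the Poincar\'e inequality holds for some $x$ and $T$. Put $t=T/2$ and let $\psi\in\Lip_c$ be non-constant. By Lemma~\ref{lem:basic}\,(a) there is an admissible $u$ with $\Var_x(\psi(X_t))=\E_x\langle d\psi(X_t),u_t\rangle=0$, which is impossible.
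\end{proof}

\begin{remark}\label{re:drift}
Adding a bounded horizontal drift to the generator replaces $\PP_x$ on $[0,T]$ by $\varrho\,\PP_x$, where $\varrho$ and $1/\varrho$ have moments of all orders by Girsanov's theorem. If $u$ is admissible for $\varrho\,\PP_x$, then $\varrho u$ is admissible for $\PP_x$ with any smaller exponent $p>1$. So the first claim of Theorem~\ref{th:Cauchy} also applies to the connection sub-Laplacians of \cite{CGT} on compact manifolds. The vector fields used there are the sum of a horizontal term and a vertical term built from the torsion. On a contact manifold, no non-zero horizontal field can take their place, even an anticipating one.
\end{remark}

\subsection{Spaces with and without curvature bounds}
An $\mathrm{RCD}(K,N)$ space with $N<\infty$ is a PI space \cite{Raj}, and it satisfies $|dP_tf|\le\e^{-Kt/2}P_t|df|$, see \cite{Sav}. By the Markov property and induction on the number of times,
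\[
|d\,\E_\cdot[F]|(x)\le\sum_t\e^{-Kt/2}\,\E_x|d_tF| .
\]
Thus (ii) holds, and Theorem~\ref{th:main} recovers the rectifiability of these spaces \cite{MN} without using the splitting theorem.

No curvature bound is needed, however. Consider $\R^k$ with the measure $\e^{-W}dx$, where $W$ is any Lipschitz function. Condition (i) holds by the Cameron--Martin formula and the argument of Remark~\ref{re:drift}, while a lower Ricci bound would require $W$ to be semiconvex.

\subsection{How to understand the hypotheses}
Two features of Theorem~\ref{th:main} cannot be dropped. First, the inequalities have to hold on path space. For functions of a single time, (ii) is true on the Heisenberg group \cite{Li}. Second, some integrability is needed. For $p<1$, the reflection coupling on the Heisenberg group satisfies (iii), see \cite{BJ}. Our proof does not cover the endpoint $p=1$. Nor do we claim that every rectifiable PI space satisfies (i)--(vi).

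\appendix
\section{Lipschitz approximations}\label{sec:app}
We work on the spaces $M_n$, with the conventions of Section~\ref{ss:blowup}. Only the estimates of Section~\ref{sec:setting} are used.

\subsection{Truncation}
The first lemma uses the Lipschitz truncation method, which goes back to \cite{AF}.

\begin{lemma}\label{lem:trunc}
For every $s>0$, we have $P_s\cB\subset\cR$.
\end{lemma}

\begin{proof}
As $P_s\colon L^2\to W^{1,2}$ is uniformly bounded, it suffices to consider $v=P_sg$ with $g$ confined and $|g|\le1$. Then $|v|\le1$ and $\|v\|_{W^{1,2}}+\|Lv\|_2\le C$. Moreover, $\epsilon_R=\sup_n\|v1_{M\setminus B_R}\|_2\to0$ as $R\to\infty$. Let $v'=\theta_Rv$, with the cut-off $\theta_R$ of Section~\ref{ss:partII}. Then $\|v-v'\|_2\le\epsilon_R$ and
\[
\|d(v-v')\|_2^2=-\big(Lv,(1-\theta_R)^2v\big)+\int v^2|d\theta_R|^2dm\le C\epsilon_R .
\]
Since $p_0<2$, the Poincar\'e inequality and the maximal theorem provide a function $G$ with $\|G\|_2\le C\|v'\|_{W^{1,2}}\le C$ and
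\[
|v'(x)-v'(y)|\le d(x,y)\big(G(x)+G(y)\big),
\]
see \cite{HK}. We have $\sum_{l\ge1}4^lm(G>2^l)\le2\|G\|_2^2$. So, given $N$, we can choose $\lambda\in\{2,4,\dots,2^N\}$, depending on $n$, such that $\lambda^2m(G>\lambda)\le C/N$.

The function $v'$ is $2\lambda$-Lipschitz on $\{G\le\lambda\}\cup(M\setminus B_{R+2})$. Extend it from this set to a $2\lambda$-Lipschitz function $\psi$ with $|\psi|\le1$. This is a tame sequence. The difference $z=v'-\psi$ and its differential vanish almost everywhere outside $\{G>\lambda\}$. Hence $\|z\|_2\le CN^{-1/2}$ and
\begin{align*}
\|dz\|_2^2&=-(Lv,z)-\int\langle d(v-v')+d\psi,dz\rangle\,dm\\
&\le CN^{-1/2}+C\big(\epsilon_R^{1/2}+N^{-1/2}\big)\|dz\|_2 .
\end{align*}
Thus $\sup_n\|v-\psi\|_{W^{1,2}}$ is arbitrarily small for large $R$ and $N$.
\end{proof}

\subsection{Square functions}
The sum $\sum_{J<j\le N}(1-P_{s_j})P_{s_j}g$ telescopes to $(P_{s_N}-P_{s_J})g$. On a general PI space the functions $P_{s_j}g$ need not be Lipschitz, so we modify them.

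\begin{lemma}\label{lem:square}
Let $g\in L^2$ with $|g|\le1$, and let $0<\ve<1$. There are Lipschitz functions $f_j$, $j\ge0$, with $|f_j|\le1$ and the following properties. Put $\omega_j=r_j[f_j]_{r_j}$ and $\Theta=\sum_{J<j\le N}(1-P_{s_j})f_j$, where $0\le J<N$.
\begin{enumerate}[\rm (a)]
\item $\sum_j\|\omega_j\|_2^2\le C_\ve\|g\|_2^2$ and $\|\Theta-(P_{s_N}-P_{s_J})g\|_2\le C\sqrt\ve\,\|g\|_2$.
\item Let $\psi\in\Lip_c$ be $1$-Lipschitz and let $1\le\nu<\infty$. The norms of $\Theta$, $\sum_j\omega_j^2$ and $\sum_j\beta_j(\psi)^2$ in $L^\nu(\varpi\,dm)$ are bounded by a constant $C_{\ve,\nu}$ which does not depend on $g$, $\psi$, $J$ or $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\rho\le1$, let $\Pi_\rho G=\sum_lG_{B(x_l,\rho)}\vartheta_l$ be the discrete convolution. Here $\{x_l\}$ is a maximal $\rho$-separated set, and $\{\vartheta_l\}$ is a $C/\rho$-Lipschitz partition of unity subordinate to the balls $B(x_l,2\rho)$. The following estimates are standard consequences of \eqref{eq:PI}, see \cite{HK,HKST}:
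\begin{gather}
|\Pi_\rho G|(z)+\rho\lip\Pi_\rho G(z)\le C\sup_{B(z,C\rho)}|G|,\label{eq:Pi1}\\
\lip\Pi_\rho G(z)^2\le C\fint_{B(z,C\rho)}|dG|^2dm,\qquad\|G-\Pi_\rho G\|_2\le C\rho\|dG\|_2.\label{eq:Pi2}
\end{gather}
We define $G_j=P_{s_j}g$ and $f_j=\Pi_{\ve r_j}G_j$. These depend linearly on $g$.

(a) Put $c_j=r_j\|dG_j\|_2$. By the spectral theorem, $\sum_jc_j^2\le C\|g\|_2^2$. By \eqref{eq:Pi2} and doubling,
\[
\omega_j(x)^2\le C_\ve r_j^2\int\frac{\e^{-2\kappa d(x,y)/r_j}}{m(B(y,r_j))}\,|dG_j|^2(y)\,dm(y).
\]
Integrating in $x$ and using \eqref{eq:moments}, we get $\|\omega_j\|_2\le C_\ve c_j$.

Next, let $z_j=f_j-G_j$. By \eqref{eq:Pi2}, we have $\|z_j\|_2\le C\ve c_j$ and $r_j\|dz_j\|_2\le Cc_j$. Hence $\|(-s_jL)^{1/4}z_j\|_2\le C\sqrt\ve\,c_j$. The sum $\sum_j(s_j\lambda)^{-1/2}(1-\e^{-s_j\lambda/2})^2$ is bounded for $\lambda>0$. So, for all $v\in L^2$,
\[
\Big|\sum_{J<j\le N}\big(z_j,(1-P_{s_j})v\big)\Big|\le C\sqrt\ve\,\Big(\sum_jc_j^2\Big)^{1/2}\|v\|_2 .
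\]
This is the second estimate.

(b) Each of the three functions is a sum $\sum_jQ_j$, where $Q_j$ is $(1-P_{s_j})f_j$ for $J<j\le N$, or $\omega_j^2$, or $\beta_j(\psi)^2$. Fix a large radius $R_0$. We claim that for all $x,y$ and all balls $B$ of radius $r\le R_0$,
\begin{equation}\label{eq:BMO}
|Q_j(x)-Q_j(y)|\le C_\ve\Big(\frac{d(x,y)}{r_j}\Big)^\gamma,\qquad\fint_B\Big|\sum_{r_j\le r}Q_j\Big|\,dm\le C_\ve .
\end{equation}

For the first estimate, note that $f_j$, $P_{s_j}f_j$, $\omega_j$ and $\beta_j(\psi)$ are bounded by $C_\ve$. The function $f_j$ is $C_\ve/r_j$-Lipschitz by \eqref{eq:Pi1}. So is $\omega_j$, because $\omega_j(y)\le\e^{\kappa d(x,y)/r_j}\omega_j(x)$. The H\"older estimates for $P_{s_j}f_j$ and $\beta_j(\psi)$ follow by integrating \eqref{eq:Holder} against $|f_j|$ and $|\psi-\psi(x)|$, respectively.

For the second estimate in the first two cases, split $g=g1_{2B}+g'$. The contribution of $g1_{2B}$ is controlled by (a) and doubling. By Markov's inequality and \eqref{eq:moments},
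\[
|P_{s_j}g'(z)|\le\PP_z\big(d(X_{s_j},B)\ge r\big)\le\big(d(z,B)+Cr_j\big)/r .
\]
By \eqref{eq:Pi1}, the functions $\omega_j$ and $(1-P_{s_j})f_j$ built from $g'$ are therefore bounded by $C_\ve r_j/r$ on $B$. These bounds are summable over $r_j\le r$.

In the third case, let $b$ be the center of $B$, and let $\theta$ be a $1/r$-Lipschitz cut-off which equals $1$ on $2B$ and $0$ outside $3B$. Write $\psi-\psi(b)=\psi'+\psi''$ with $\psi'=\theta\,(\psi-\psi(b))$. Then $\psi'$ is $4$-Lipschitz, and $\sum_j\|\beta_j(\psi')\|_2^2\le Cm(B)$ by \eqref{eq:spectral}. The function $\psi''$ is $5$-Lipschitz and vanishes on $2B$. So for $x\in B$,
\[
\beta_j(\psi'')(x)\le\frac5{r_jr}\,\E_x\big[d(x,X_{s_j})^2\big]\le Cr_j/r .
\]
This proves \eqref{eq:BMO}.

By the first estimate in \eqref{eq:BMO}, the oscillation of $\sum_{r_j>r}Q_j$ on $B$ is at most $C_\ve$. By the second, $Q=\sum_jQ_j$ thus has bounded mean oscillation on all balls of radius at most $R_0$, and $\fint_B|Q|\,dm\le C_\ve$ on balls of radius one. The John--Nirenberg inequality for doubling measures (see \cite[Chapter~3]{BB}) gives $\fint_B|Q|^\nu dm\le C_{\ve,\nu}$ for all balls of radius one. Finally, we cover $M$ by such balls with bounded overlap and use $\int\varpi\,dm\le C$.
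\end{proof}

\end{document}
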